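\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\dP}{\mathbb P}
\newcommand{\dE}{\mathbb E}
\newcommand{\dR}{\mathbb R}
\newcommand{\Td}{\mathbb T_d}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\hs}{h_\star}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\var}{\operatorname{var}}
\newcommand{\cvp}{\overset{\dP_{ann}}{\longrightarrow}}

\title{Birth of a Gaussian giant: near-critical level-sets\\ of the free field on random regular graphs}
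\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent\textbf{Abstract.} We consider the zero-average Gaussian Free Field on a uniform $d$-regular graph with $n$ vertices, above a level $h_n$ that tends to the percolation threshold $\hs$ of the $d$-regular tree at an arbitrary speed. For fixed $h<\hs$, Conchon-Kerjan showed that the largest component has $(1+o(1))\eta(h)n$ vertices, $\eta$ being the percolation probability on the tree. We prove that this remains true along $h_n<\hs$ if and only if $(\hs-h_n)n^{1/3}\to\infty$. When $|\hs-h_n|n^{1/3}\to\infty$, the largest non-giant components have size $(K+o(1))(\hs-h_n)^{-2}\log(|\hs-h_n|^3n)$, with an explicit $K$. Inside the window $\hs-h_n=O(n^{-1/3})$, the component sizes divided by $n^{2/3}$ converge in law to Aldous' limit for the critical Erd\H{o}s--R\'enyi graph. The proof conditions on the field and explores the graph with a weighted edge switching.

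\medskip
\noindent\textbf{Keywords:} Gaussian free field, percolation, random graphs, critical window.

\noindent\textbf{MSC2020 subject classifications:} 60K35, 60G15, 60C05, 05C80.

\section{Introduction}
\subsection{Overview}
The level-sets of the Gaussian Free Field (GFF) form a percolation model with strong correlations. On the $d$-regular tree $\Td$, Sznitman \cite{Sz} characterized its threshold $\hs$ through an integral operator. Ab\"acherli and \v{C}ern\'y \cite{AC1} studied the two off-critical phases, and \v{C}ern\'y and Locher \cite{CL} the behaviour at and near $\hs$.

On a random $d$-regular graph with $n$ vertices, the picture is known for every fixed level $h\ne\hs$. If $h>\hs$, all components have size $O(\log n)$ \cite{AC2}. If $h<\hs$, the main theorem of Conchon-Kerjan \cite{CK} gives a giant component of size $(\eta(h)+o(1))n$ and a second component of size $\Theta(\log n)$. \v{C}ern\'y \cite{Ce} extended the first of these two statements to deterministic tree-like expanders.

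These results do not describe how the giant appears. To our knowledge, the only information at $h=\hs$ is that all components have size $o(n)$, which follows from monotonicity and the continuity of $\eta$. In this paper, we find the sizes of the largest components for all sequences $h_n\to\hs$ outside the critical window, and their limit law inside it.

\subsection{Setting}
Fix $d\ge3$. Let $\cG_n$ be a uniform simple $d$-regular graph on $n$ vertices ($dn$ even), and $Q$ the transition matrix of the simple random walk on it. With high probability (w.h.p.) $\cG_n$ is connected. The zero-average Green function $G$ is then the inverse of $\mathrm{Id}-Q$ on functions of zero sum, extended by $0$ on constants. The \textbf{zero-average GFF} $\psi$ is the centred Gaussian field with covariance $G$. We write $\dP_{ann}$ for the joint law of $(\cG_n,\psi)$.

The GFF on $\Td$ has covariance $G_{\Td}(x,y)=g_0\rho^{\mathrm{dist}(x,y)}$, where
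\[
\rho:=\frac1{d-1},\qquad g_0:=\frac{d-1}{d-2},\qquad\text{and we set}\quad\varsigma^2:=g_0(1-\rho^2)=\frac d{d-1}.
\]
Let $\nu$ and $p(a,\cdot)$ be the densities of $\mathcal N(0,g_0)$ and $\mathcal N(\rho a,\varsigma^2)$, and $Pf(a):=\int p(a,b)f(b)\,db$. The values at the two ends of an edge of $\Td$ have the symmetric density $\mu(a,b):=\nu(a)p(a,b)$. Let $\eta(h)$ be the probability that the root of $\Td$ lies in an infinite component of the level-set above $h$, and $\hs:=\inf\{h:\eta(h)=0\}$.

By \cite[Propositions 3.1 and 3.3, Corollary 4.5]{Sz}, $0<\hs<\infty$, the operator
\[
\cL f:=(d-1)\one_{[\hs,\infty)}P(f\one_{[\hs,\infty)})
\]
is self-adjoint and compact on $L^2(\nu)$, and $1$ is a simple eigenvalue. Its normalized eigenfunction $\chi$ vanishes below $\hs$ and is continuous and positive on $[\hs,\infty)$. With $m_k:=\int\chi^k\,d\nu$, define
\begin{equation}\label{eq:const}
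\begin{gathered}
\beta:=\frac{\nu(\hs)\chi(\hs)^2}{(d-1)m_1},\qquad \sigma^2:=\frac{(d-2)m_3}{(d-1)^2m_1},\qquad \gamma:=\frac{\sigma^2}{dm_1},\\
K_1:=\frac{(\sigma/\gamma)^{2/3}}{d-1},\qquad K_2:=\frac{\beta}{\sigma^{2/3}\gamma^{1/3}}.
\end{gathered}
\end{equation}

\subsection{Results}
Given a level $h_n$, let $\cC_i^{(n)}$ be the $i$-th largest component of the subgraph induced by $\{\psi\ge h_n\}$. For $\lambda\in\dR$ and a standard Brownian motion $B$, let $\zeta_1(\lambda)\ge\zeta_2(\lambda)\ge\dots$ be the lengths of the excursions of $z\mapsto B(z)+\lambda z-z^2/2$ above its running minimum. Aldous \cite{Al} proved that they are a.s.\ positive and square summable.

\begin{theorem}\label{thm:main}
Let $\delta_n:=\hs-h_n\to0$.
\begin{enumerate}
\item[(i)] If $\delta_nn^{1/3}\to+\infty$, then $\eta(h_n)\sim2K_1K_2\delta_n$, and for every fixed $i\ge2$,
\[
\frac{|\cC_1^{(n)}|}{\eta(h_n)n}\cvp1,\qquad \frac{|\cC_i^{(n)}|}{\delta_n^{-2}\log(\delta_n^3n)}\cvp\frac{2K_1}{K_2^2}.
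\]
\item[(ii)] If $\delta_nn^{1/3}\to\lambda\in\dR$, then under $\dP_{ann}$, in the sense of finite-dimensional distributions,
\[
\Big(\frac{|\cC_i^{(n)}|}{K_1n^{2/3}}\Big)_{i\ge1}\longrightarrow\big(\zeta_i(K_2\lambda)\big)_{i\ge1}.
\]
\item[(iii)] If $\delta_nn^{1/3}\to-\infty$, then for every fixed $i\ge1$,
\[
\frac{|\cC_i^{(n)}|}{\delta_n^{-2}\log(|\delta_n|^3n)}\cvp\frac{2K_1}{K_2^2}.
\]
\end{enumerate}
\end{theorem}

\noindent This gives the exact range of validity of the law of large numbers in \cite[Theorem 1.1]{CK}.

\begin{corollary}\label{cor}
Let $(h_n)$ be any bounded sequence with $h_n<\hs$. Then $|\cC_1^{(n)}|/(\eta(h_n)n)\cvp1$ if and only if $(\hs-h_n)n^{1/3}\to\infty$.
\end{corollary}

\subsection{Discussion and open questions}
\textbf{Bond percolation.} With $K_1=K_2=1$, the asymptotics of Theorem~\ref{thm:main} are those of the Erd\H{o}s--R\'enyi graph with edge probability $(1+\delta_n)/n$, due to Bollob\'as \cite{Bo84}, \L uczak \cite{Lu} and Aldous \cite{Al}. Nachmias and Peres \cite{NP} proved their counterparts for Bernoulli percolation on $\cG_n$. We follow \cite{Al,NP} in reading the components off the excursions of an exploration walk.

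\medskip\noindent
\textbf{Dependent models.} \v{C}ern\'y and Teixeira \cite{CT} found a window of width $n^{-1/3}$ for the vacant set of the random walk on $\cG_n$, using that this set is a mixture of random graphs with prescribed degrees. The work closest to ours is that of Goswami and Pal \cite{GP1,GP2}, on the zero-average GFF on the \emph{metric graph} of an arbitrary bounded-degree expander. They obtain the order $n^{2/3}$ in a window of width $n^{-1/3}$, one-sided bounds up to constants outside it, and a logarithmic bound on the second component at fixed supercritical levels. That is a different percolation model, with threshold $0$. Its analysis uses that the continuous field equals the level on the boundary of a cluster, which has no analogue here.

\medskip\noindent
\textbf{What is not covered.} By Markov's inequality, (i) and (iii) also hold under the quenched law for most graphs. We prove (ii) only under the annealed law. We do not identify the constant in the $\Theta(\log n)$ of \cite{CK} at a fixed level, and we do not treat deterministic graphs.

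\subsection{Proof outline}
In \cite{CK}, the graph is explored first and the field is then compared with the GFF on $\Td$, on $o(\sqrt n)$ vertices at a time. In the window we must explore $n^{2/3}$ vertices and know the drift of each step up to $o(n^{-1/3})$. We therefore reverse the order: we reveal the whole field, and then explore the graph. There are three ingredients.
\begin{enumerate}
\item[1)] Given $\psi$, the graph is a weighted pairing, whose weight involves the determinant of the Laplacian. Switching two distant tree-like edges leaves this determinant almost unchanged (Lemma~\ref{lem:switch}).
\item[2)] We switch the edge being explored with an unexplored edge, chosen with a suitable weight. This shows that the next value follows the kernel $p$, up to an explicit correction due to the edges already used (Lemma~\ref{lem:step}).
\item[3)] We give the active half-edges a weight proportional to $\chi$, as in the martingale of \cite{Sz}. Their total weight behaves like $\sigma B(t)+\beta\delta_nt-\gamma t^2/(2n)$, uniformly over all time intervals (Proposition~\ref{prop:bm}). The three regimes follow from this one statement.
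\end{enumerate}
Switchings go back to McKay \cite{MK}. Joos and Perarnau \cite{JP} used them to explore critical Bernoulli percolation on regular graphs.

\subsection{Plan of the rest of the paper}
Sections~\ref{sec:basic} and~\ref{sec:tree} collect estimates on $\cG_n$ and on $\Td$, most of which are proved in the Appendix. Section~\ref{sec:explo} defines the exploration, Section~\ref{sec:step} analyses one step, and Section~\ref{sec:bm} adds the steps up. Theorem~\ref{thm:main} and Corollary~\ref{cor} are proved in Section~\ref{sec:sizes}.

\subsection{Further definitions}
We fix a sequence $\delta_n\to0$, take $n$ large, and set
\[
\eps:=\max(|\delta_n|,n^{-1/3}),\quad \ell:=1+\log(\eps^3n),\quad L:=\lceil\eps^{-2}\ell\rceil,\quad A:=2\varsigma\sqrt{\log(1/\eps)}.
\]
We will often use that $n^{-1}\le\eps^3$, $L\le2\eps n$ and $\log n\le\eps^{1.99}L$. A vertex $x$ is \textbf{closed} if $\psi_x<h_n$, \textbf{regular} if $h_n\le\psi_x\le A$, and \textbf{high} if $\psi_x>A$. The \textbf{high cluster} of $x$ is its component in $\{\psi>A\}$, and $W(x)$ is its size ($0$ if $x$ is not high). Constants $c,C>0$ do not depend on $n$, and $o_\dP(u_n)$ denotes a quantity whose ratio to $u_n$ tends to $0$ in probability.

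\section{Basic properties}\label{sec:basic}
\subsection{The graph}
We realize $\cG_n$ as a uniform pairing of $dn$ half-edges, conditioned to give a simple connected graph, and write $\dP$ for the joint law of the pairing and the field. A uniform pairing is simple with probability bounded below, and the conditioning on connectedness changes probabilities by $o(1)$. It is thus enough to work under $\dP$.

Call $\cG_n$ an \textbf{expander} if its spectral gap is at least $c_0$. In this case, let
\[
\kappa(x):=\min\Big(1,\sum_{y:\,\mathrm{dist}(x,y)\le1}\big|G(x,y)-g_0\rho^{\mathrm{dist}(x,y)}\big|\Big).
\]
Otherwise, let $\kappa\equiv1$. Put $\cK:=\sum_x\kappa(x)$.

\begin{proposition}\label{prop:graph}
If $c_0>0$ is small enough, then $\cG_n$ is an expander with probability $1-O(n^{-6/5})$, and $\dE\cK\le C\log n$. On an expander, $\sum_y|G(x,y)|\le C\log n$ for all $x$.
\end{proposition}

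\subsection{The field}
For $F:\dR^2\to\dR$, let $\langle F\rangle:=\frac1{dn}\sum_{(u,v)}F(\psi_u,\psi_v)$, the sum being over oriented edges.

\begin{lemma}[\textbf{Edge averages}]\label{lem:edges}
For bounded measurable $F$,
\[
|\dE\langle F\rangle-\mu(F)|\le C\|F\|_\infty\frac{\log n}n,\qquad
\dE|\langle F\rangle-\mu(F)|\le C\|F\|_{L^2(\mu)}\sqrt{\frac{\log n}n}+C\|F\|_\infty\frac{\log n}n.
\]
\end{lemma}

Let $\cE_0$ be the event that $\max\psi\le A':=(2.2\,g_0\log n)^{1/2}$, that $\max W\le(\log n)/A$, and that at least $\nu([\hs+1,\hs+2])n/2$ vertices have their value in $[\hs+1,\hs+2]$.

\begin{lemma}[\textbf{High values}]\label{lem:high}
We have $\dP(\cE_0)\to1$ and $\dE[e^{101W(x)}\one_{\cE_0}]\le C$. There is $K_0\ge\hs+2$ such that w.h.p., in every connected set of at least $\log n$ vertices, at least half of the vertices satisfy $\psi\le K_0$.
\end{lemma}

\subsection{Switchings}
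Let $D$ be the determinant of $\mathrm{Id}-Q$ on functions of zero sum. On this space, $\psi$ has density proportional to $D^{1/2}\exp(-\frac12\psi^\top(\mathrm{Id}-Q)\psi)$. Hence, given $\psi$, a simple pairing has probability proportional to
\begin{equation}\label{eq:weight}
D^{1/2}\exp\Big(\frac1d\sum_{\text{edges }\{u,v\}}\psi_u\psi_v\Big).
\end{equation}
Take half-edges $i,i'$ at vertices $x,u$, paired with $j,j'$ at vertices $y,v$. The \textbf{switching} replaces $\{i,j\},\{i',j'\}$ by $\{i,j'\},\{i',j\}$. Let $D'$ be the new determinant. Set $q(i,i'):=\min(1,\sqrt{D'/D})$ if $x,y,u,v$ are distinct and the new graph is simple, and $q(i,i'):=0$ otherwise. For fixed $i,i'$, the switching is an involution of the set of pairings with $q>0$, and it preserves $D^{1/2}q$.

\begin{lemma}\label{lem:switch}
For every $i$, there are numbers $\alpha(i')\ge0$ with $\sum_{i'}\alpha(i')\le C(\cK+\log n)$ and
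\[
1-q(i,i')\le C(\kappa(x)+\kappa(y))+\alpha(i'),\qquad q(i,i')\ge\tfrac13-\alpha(i').
\]
\end{lemma}

\begin{proof}
If $\cG_n$ is not an expander, take $\alpha\equiv1$. Otherwise, for a large constant $C'$, take
\[
\alpha(i'):=C'\Big(\kappa(u)+\kappa(v)+\sum_{x'\in\{x,y\},\,u'\in\{u,v\}}\big(|G(x',u')|+\one_{\mathrm{dist}(x',u')\le1}\big)\Big).
\]
Its sum is bounded by Proposition~\ref{prop:graph}. We may assume $\alpha(i')<1$, so that the four vertices are distinct and the new graph is simple. Let $f_1:=\one_x-\one_u$, $f_2:=\one_v-\one_y$ and $G_{kl}:=f_k^\top Gf_l$. The switching adds $(f_1f_2^\top+f_2f_1^\top)/d$ to $Q$, hence
\[
D'/D=(1-G_{12}/d)^2-G_{11}G_{22}/d^2.
\]
At the tree values $G_{12}=-\frac2{d-2}$ and $G_{11}=G_{22}=\frac{2(d-1)}{d-2}$, the right-hand side equals $1$. This gives the first bound.

For the second, let $G_\pm:=G_{11}+G_{22}\pm2G_{12}\ge0$. Since $G_{11}G_{22}\le(G_{11}+G_{22})^2/4$,
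\[
D'/D\ge\big(1-G_+/(2d)\big)\big(1+G_-/(2d)\big).
\]
Now $G_+$ is the quadratic form of $G$ at $(\one_x-\one_y)+(\one_v-\one_u)$. The first bracket contributes $d$ times the effective resistance across an edge, so at most $d$. The second bracket and the cross term contribute $2+O(1/C')$. Thus $1-G_+/(2d)\ge\frac16-O(1/C')\ge\frac19$.
\end{proof}

\section{The Gaussian Free Field on $\Td$}\label{sec:tree}
\subsection{Weights and averages}
Let $I:=[\hs/2,\infty)$. By \cite[Proposition 3.1]{AC1}, $ca\le\chi(a)\le Ca$ for $a\ge\hs$. The function $w:=P\chi$ is smooth, equals $\chi/(d-1)$ on $[\hs,\infty)$, and satisfies $w\ge c$ and $w+|w'|\le C(1+a)$ on $I$. Define
\[
\pi(da):=\frac{\chi(a)\nu(a)\,da}{m_1},\qquad \var:=P(\chi^2)-(P\chi)^2,\qquad V(a):=\exp\Big(\frac{a_+^2}{5\varsigma^2}\Big).
\]
We have $V(A)=\eps^{-4/5}$, and $\pi(V)<\infty$ because $g_0/\varsigma^2\le4/3$. The symmetry of $\mu$ gives
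\begin{equation}\label{eq:means}
\pi\big(\chi(\hs)p(\cdot,\hs)\big)=\beta,\qquad\pi(\var)=\sigma^2.
\end{equation}
A Gaussian integral gives $PV(a)\le C\exp(\rho^2a^2/(3\varsigma^2))\le CV(a)^{1/2}$ on $I$. Treating large $a$ with this bound and bounded $a$ by dominated convergence, we get
\begin{equation}\label{eq:trunc}
P\big(V\,|\one_{[h_n,A]}-\one_{[\hs,\infty)}|\big)=o(1)V\quad\text{uniformly on }I.
\end{equation}

\begin{lemma}[\textbf{Poisson equation}]\label{lem:poisson}
If $f$ is measurable and $|f|\le CV$ on $I$, there is $\tilde f$ with $|\tilde f|\le C'V$ and $\tilde f-(d-1)P(\tilde f\one_{[\hs,\infty)})=f-\pi(f)$ on $I$.
\end{lemma}

\begin{lemma}\label{lem:slope}
As $h\uparrow\hs$, $\eta(h)\sim2K_1K_2(\hs-h)$.
\end{lemma}

\subsection{The switching weight}
For $a\in I$, let
\begin{equation}\label{eq:theta}
\theta_a(a',b'):=\one_{[-1,0]}(a')\frac{p(a,b')}{\mu(a',b')}=\frac{\one_{[-1,0]}(a')}{\nu(a')}\exp\Big(\frac{(a-a')b'}d-\frac{a^2-a'^2}{2d(d-1)}\Big).
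\end{equation}
By construction $\int\theta_a(a',b')g(b')\,d\mu=Pg(a)$. With $U(a',b'):=\one_{[-1,0]}(a')V(b')$, we have
\begin{equation}\label{eq:thetabound}
(1+a)(1+|b'|)\big(\theta_a+|\partial_a\theta_a|\big)(a',b')\le CV(a)^{0.99}\,U(a',b').
\end{equation}
For $b'<0$ this holds since $a-a'\ge\hs/2$. For $b'\ge0$, the exponent in \eqref{eq:theta} is $(\rho ab'-\rho^2a^2/2)/\varsigma^2+O(1+b')$, and the form $(0.198+\rho^2/2)a^2-\rho ab'+0.2\,b'^2$ is positive definite for $\rho\le1/2$.

Since $\mu(a',b')\le C\exp(-b'^2/(2\varsigma^2))$ for $a'\le0\le b'$, we have $U\in L^2(\mu)$ and
\begin{equation}\label{eq:Utail}
\mu(U^r\one_{b'>A})\le C\eps^{2-4r/5}\qquad(1\le r\le2).
\end{equation}
By \eqref{eq:thetabound} and \eqref{eq:Utail}, $\int_A^\infty(1+b)p(a,b)\,db\le C\eps^{1.2}V(a)$. Hence $\chi_n:=(d-1)w\one_{[h_n,A]}$ satisfies, on $I$,
\begin{equation}\label{eq:chin}
P\chi_n(a)-w(a)=\delta_n\chi(\hs)p(a,\hs)+O(\eps^{1.2}V(a)).
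\end{equation}

\section{Exploration of the level-set}\label{sec:explo}
At the start we know $\psi$ and the edges whose two ends are high. We keep a stack of half-edges, initially empty. Call a vertex \textbf{eligible} if its value lies in $[h_n,K_0]$.

\medskip\noindent
\textbf{Step $t\ge1$.} If the stack is empty, pick a \textbf{root} uniformly among the undiscovered eligible vertices, discover it and push its $d$ half-edges. (If there is none, the exploration ends.) Then pop the top half-edge $i_t$ and reveal its partner $j_t$. Let $x_t,y_t$ be their vertices, $a_t:=\psi_{x_t}$ and $b_t:=\psi_{y_t}$.
\begin{enumerate}
\item If $y_t$ is closed, do nothing more. Set $\omega_t:=0$.
\item If $y_t$ is regular and undiscovered, discover it and push its $d-1$ other half-edges. Set $\omega_t:=0$.
\item If $y_t$ is regular and already discovered, then $j_t$ is in the stack; delete it. Set $\omega_t:=1$.
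\item If $y_t$ is high, reveal all edges meeting its high cluster. Discover this cluster and its regular neighbours. Delete from the stack the half-edges just revealed, and push the unrevealed half-edges of the newly discovered regular vertices. Set $\omega_t:=W(y_t)$.
\end{enumerate}
The stack consists of the unrevealed half-edges of the discovered regular vertices, so $a_t\in[h_n,A]$. It becomes empty exactly when a component of the level-set has been completed.

Give the weight $w(\psi_x)$ to each half-edge at $x$. Let $S_t$ be the weight of the stack after step $t$, let $R_t$ be the total weight pushed by the roots in steps $1,\dots,t$, and let $X_t:=S_t-R_t$. Then
\begin{equation}\label{eq:incr}
X_t-X_{t-1}=\chi_n(b_t)-w(a_t)+O(A\omega_t).
\end{equation}
Each root has bounded weight. Moreover $X_r\ge-R_r$, with equality when the stack is empty. Therefore
\begin{equation}\label{eq:R}
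R_t=-\min_{r\le t}X_r+O(1).
\end{equation}
From now on, fix $z_0>0$ and let $N:=\lfloor z_0\eps n\rfloor$. The next two sections prove the following.

\begin{proposition}[\textbf{Brownian approximation}]\label{prop:bm}
W.h.p.\ the exploration lasts at least $N$ steps. On an extension of the probability space, there are a standard Brownian motion $B$ and random times $0=T_0\le T_1\le\dots$ such that, uniformly in $0\le s\le t\le N$,
\begin{align*}
X_t-X_s&=B(T_t)-B(T_s)+(t-s)\Big(\beta\delta_n-\gamma\frac{s+t}{2n}\Big)+o_\dP(\eps)(t-s+L),\\
T_t-T_s&=\sigma^2(t-s)+o_\dP(1)(t-s+L),\qquad\quad\sum_{s<r\le t}\omega_r=o_\dP(1)(t-s+L).
\end{align*}
\end{proposition}

\section{One step of the exploration}\label{sec:step}
Let $\cF_t$ be generated by the initial information, the first $t$ steps, and the root of step $t+1$ if there is one. Write $\dE_t:=\dE[\,\cdot\,|\,\cF_{t-1}]$. Note that $i_t$ and $a_t$ are $\cF_{t-1}$-measurable.

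\subsection{Control of the errors}
A \textbf{test function of size $\Lambda$} is a deterministic measurable function $g(a,b)$ on $[h_n,A]\times\dR$ that vanishes for $b>A$, is $C^1$ in $a$, and satisfies $|g|+|\partial_ag|\le\Lambda$. Both $g$ and $\Lambda$ may depend on $n$. Write $Pg(a):=\int p(a,b)g(a,b)\,db$, and denote by $\mathsf 1$ the test function $\one_{b\le A}$. Each argument below involves a fixed finite family of test functions, which we take to contain $\mathsf 1$. Summing over this family, set
\begin{align*}
Z&:=\sum_g\ \sup_{a\in[h_n,A]}\frac{|\langle\theta_a(a',b')g(a,b')\rangle-Pg(a)|}{\Lambda V(a)}+\eps^{-4/5}\,\frac{\cK+\log n}n,\\
Z'&:=\frac{\one_{\cE_0}}{dn}\sum_{(u,v)}U(\psi_u,\psi_v)\one_{\psi_v>A}\,e^{W(v)}.
\end{align*}

\begin{lemma}\label{lem:Z}
We have $\dE Z\le n^{-0.49}$ and $\dE Z'\le\eps^{1.17}$.
\end{lemma}

\begin{proof}
By \eqref{eq:thetabound}, the function $\theta_ag/(\Lambda V(a))$ and its derivative in $a$ are bounded by $CU\one_{b'\le A}$. The latter is bounded in $L^2(\mu)$ and is at most $C\eps^{-4/5}$. Use $\sup_{[h_n,A]}|f|\le|f(h_n)|+\int_{h_n}^A|f'|$ and Lemma~\ref{lem:edges} to get
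\[
\dE Z\le CA\Big(\sqrt{(\log n)/n}+\eps^{-4/5}(\log n)/n\Big)\le n^{-0.49}.
\]
Next, $F:=U\one_{A<b'\le A'}$ is at most $V(A')\le n^{0.587}$. By Lemma~\ref{lem:edges} and \eqref{eq:Utail},
\[
\dE\langle F^{1.01}\rangle\le C\eps^{1.192}+n^{-0.4}\le\eps^{1.19}.
\]
H\"older's inequality with exponents $1.01$ and $101$, and Lemma~\ref{lem:high}, give the bound on $\dE Z'$.
\end{proof}

Let $K_3:=(\pi(V)+1)(z_0+2)$. Let $\tau$ be the first time $t\ge0$ at which one of the following holds:
\begin{enumerate}
\item[C1] $t=N$;
\item[C2] $\cE_0$ fails, or $\dE[Z|\cF_t]>n^{-0.48}$, or $\dE[Z'|\cF_t]>\eps^{1.1}$;
\item[C3] $\sum_{r\le t}V(a_r)>K_3\eps n$, or the stack has more than $\eps^{1.9}n$ elements, or the exploration ends.
\end{enumerate}
Note that $\cE_0\in\cF_0$. By Lemmas~\ref{lem:high} and~\ref{lem:Z} and Doob's maximal inequality, w.h.p.\ C2 never occurs.

Let $\kappa_t:=\dE_t[\kappa(x_t)+\kappa(y_t)]$. Distinct steps use distinct edges, so $\dE\sum_{t\le\tau}\kappa_t\le d\,\dE\cK\le C\log n$. Thus w.h.p.
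\begin{equation}\label{eq:kappa}
\sum_{t\le\tau}\kappa_t\le\eps^{-0.01}\log n\le\eps^{1.98}L.
\end{equation}

\subsection{The law of the next value}
The edges already used will enter through
\[
\Gamma_t^g(a):=\frac1{dn}\sum_{r<t}\theta_a(b_r,a_r)g(a,a_r).
\]
For $t\le\tau$, \eqref{eq:thetabound} and C3 give $|\Gamma_t^g(a)|\le C\Lambda\eps V(a)\le C\Lambda\eps^{1/5}$.

\begin{lemma}\label{lem:step}
On $\{1\le t\le\tau\}$, with $a=a_t$, and for each test function $g$ of the family,
\begin{align}
\dE_t[e^{\omega_t}-1]&\le C\eps^{1.1}V(a),\label{eq:omega}\\
\dE_t[g(a,b_t)]&=Pg(a)+\frac{\Gamma_t^{\mathsf 1}(a)Pg(a)-\Gamma_t^g(a)}{1-\Gamma_t^{\mathsf 1}(a)}+O\big(\Lambda(\eps^{1.1}V(a)+\kappa_t)\big).\label{eq:step}
\end{align}
\end{lemma}

\begin{proof}
We drop the index $t$ from $i_t,j_t,x_t,y_t,b_t$ and $\Gamma_t$. For a half-edge $i'$, we use $j',u,v$ as in Lemma~\ref{lem:switch}, and write $a':=\psi_u$, $b':=\psi_v$. Sums over $i'$ run over the half-edges that are unrevealed at time $t-1$.

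\medskip\noindent
\textbf{The switching identity.} Let $\Xi$ be an $\cF_{t-1}$-measurable antisymmetric function of two half-edges. We claim that
\begin{equation}\label{eq:identity}
\dE_t\Big[\sum_{i'}q(i,i')\,\theta_a(a',b')\,\Xi(j,j')\Big]=0.
\end{equation}
Given $\cF_{t-1}$, the pairing has the weight \eqref{eq:weight}, restricted to the pairings that contain the revealed edges and have the prescribed edges between high vertices. Fix $i'$ with $a'\in[-1,0]$. Neither $x$ nor $u$ is high, so the switching of $i$ and $i'$ preserves this set of pairings. By \eqref{eq:theta}, the product of the weight with $q\theta_a(a',b')$ equals
\[
D^{1/2}q\,\exp\big((ab+a'b')/d\big)\exp\big((a-a')b'/d\big)=D^{1/2}q\,\exp\big(a(b+b')/d\big),
\]
times a factor that the switching does not affect. This product is thus invariant, while $\Xi(j,j')$ changes sign. This proves \eqref{eq:identity}.

\medskip\noindent
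\textbf{Evaluating the sums.} Let $\Sigma^g:=\frac1{dn}\sum_{i'}q(i,i')\theta_a(a',b')g(a,b')$. A revealed oriented edge $(u,v)$ with $u$ closed and $v$ not high is of the form $(y_r,x_r)$ with $r<t$. If $q$ were replaced by $1$, the sum would therefore be
\[
\langle\theta_ag\rangle-\Gamma^g(a)=Pg(a)-\Gamma^g(a)+O(\Lambda V(a)Z).
\]
We have $\theta_a\one_{b'\le A}\le C\eps^{-4/5}V(a)$ and $\langle\theta_a\mathsf 1\rangle\le1+V(a)Z$. Also $P\mathsf 1(a)=1-O(\eps^{1.2}V(a))=1-o(1)$ and $\Gamma^{\mathsf 1}(a)=o(1)$. The two bounds of Lemma~\ref{lem:switch} then give
\begin{equation}\label{eq:Sigma}
\Sigma^g=Pg(a)-\Gamma^g(a)+O\big(\Lambda(\kappa(x)+\kappa(y)+V(a)Z)\big),\qquad\Sigma^{\mathsf 1}\ge\tfrac14-CV(a)Z.
\end{equation}

\medskip\noindent
\textbf{Proof of \eqref{eq:omega}.} Define $\phi$ on half-edges as $e-1$ on the stack, $e^{W(v)}-1$ at a high vertex $v$, and $0$ elsewhere. It is $\cF_{t-1}$-measurable, $\phi(j)=e^{\omega_t}-1$, and $\phi\le e\,n^{1/A}$ on $\cE_0$. Apply \eqref{eq:identity} to $\Xi=\phi(j)-\phi(j')$. With \eqref{eq:thetabound}, C2 and C3,
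\[
\dE_t[\phi(j)\Sigma^{\mathsf 1}]\le\dE_t\Big[\frac1{dn}\sum_{i'}\theta_a(a',b')\phi(j')\Big]\le CV(a)\big(\eps^{-4/5}\eps^{1.9}+\dE_tZ'\big)\le C\eps^{1.1}V(a).
\]
By \eqref{eq:Sigma}, $1\le4\Sigma^{\mathsf 1}+CV(a)Z$. Hence $\dE_t\phi(j)\le C\eps^{1.1}V(a)+CV(a)n^{1/A-0.48}$, and \eqref{eq:omega} follows since $A\to\infty$.

\medskip\noindent
\textbf{Proof of \eqref{eq:step}.} Take $\Xi=g(a,b)\one_{b'\le A}-\one_{b\le A}\,g(a,b')$. Then $\dE_t[g(a,b)\Sigma^{\mathsf 1}]=\dE_t[\one_{b\le A}\Sigma^g]$. Insert \eqref{eq:Sigma}, and use that $\dE_t\one_{b>A}\le C\eps^{1.1}V(a)$ by \eqref{eq:omega}. This yields
\[
\dE_t[g(a,b)]\big(1-\Gamma^{\mathsf 1}(a)\big)=Pg(a)-\Gamma^g(a)+O\big(\Lambda(\eps^{1.1}V(a)+\kappa_t)\big),
\]
which is \eqref{eq:step}.
\end{proof}

\section{The Brownian approximation}\label{sec:bm}
\subsection{Averaging over the values}
Call $(s,t]$ a \textbf{block} if $s$ is a multiple of $L$ and $s\le t\le\min(s+L,\tau)$. There are at most $N/L+1\le Ce^\ell$ choices of $s$. For a block, write $Y:=\sum_{s<r\le t}V(a_r)$ and $\Omega:=\sum_{s<r\le t}\omega_r$. W.h.p., for all blocks and all test functions of the family,
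\begin{align}
\Omega&\le C\eps^{1.1}Y+2\log n,\label{eq:Omega}\\
\Big|\sum_{s<r\le t}\big(g(a_r,b_r)-Pg(a_r)\big)\Big|&\le C\Lambda(\eps Y+\eps^{0.99}L).\label{eq:rough}
\end{align}
Indeed, by \eqref{eq:omega}, $\exp(\Omega-C\eps^{1.1}Y)$ is a supermartingale in $t$, so it exceeds $n^2$ with probability at most $n^{-2}$. This gives \eqref{eq:Omega}. By \eqref{eq:step}, $|\dE_rg(a_r,b_r)-Pg(a_r)|\le C\Lambda(\eps V(a_r)+\kappa_r)$. For given $s$, the maximal Azuma--Hoeffding inequality bounds the martingale part by $\Lambda\eps^{0.99}L$, except with probability $2\exp(-\eps^{-0.02}\ell/8)=o(e^{-\ell})$. With \eqref{eq:kappa}, this gives \eqref{eq:rough}.

\begin{lemma}\label{lem:avg}
W.h.p.\ $\tau=N$, and $Y\le(\pi(V)+1)L$ for all blocks. If $f$ is measurable and $|f|\le CV$ on $I$, then $\sum_{s<r\le t}(f(a_r)-\pi(f))=o_\dP(L)$ uniformly over blocks.
\end{lemma}

\begin{proof}
We work on the event where \eqref{eq:Omega} and \eqref{eq:rough} hold. Fix a block and let $\Delta:=\max_{s\le r,r'\le t}|X_r-X_{r'}|$. The test function $\chi_n$ has size $CA$. By \eqref{eq:incr}, \eqref{eq:chin}, \eqref{eq:Omega} and \eqref{eq:rough},
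\begin{equation}\label{eq:osc}
\Delta+A(1+\Omega)\le CA(\eps Y+\eps^{0.99}L).
\end{equation}

\noindent\textbf{Step 1: the stack changes little.} If the last root of the block is chosen in step $r$, then $S_{r-1}=0$, so $R_{r-1}-R_s\le X_s-X_{r-1}\le\Delta$. Hence $R_t-R_s\le\Delta+C$.

Call a half-edge \emph{old} if it is in the stack after step $s$. Old half-edges always lie below the others. If step $r$ is the last one of the block to pop an old half-edge, the stack after step $r-1$ thus contains only old ones. The old weight lost until then is $S_s-S_{r-1}\le\Delta$. From then on, old half-edges are lost only by this pop and through cases 3 and 4. So the old weight lost during the block is at most $\Delta+CA(1+\Omega)$. The weight of the half-edges that are in the stack at time $t$ and are not old equals this loss plus $S_t-S_s\le2\Delta+C$.

As $w\ge c$, the stacks at times $s$ and $t$ differ by at most $C(\Delta+A(1+\Omega))$ half-edges, and the roots push at most that many during the block.

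\medskip\noindent\textbf{Step 2: a telescoping sum.} Let $\tilde f$ be given by Lemma~\ref{lem:poisson}. Let $H_r$ be the sum of $\tilde f(\psi_x)$ over the half-edges of the stack after step $r$, where $x$ is the vertex of the half-edge. The test function $g(b):=(d-1)\tilde f(b)\one_{[h_n,A]}(b)$ has size $C\eps^{-4/5}$. Apart from the contribution of a root,
\[
H_r-H_{r-1}=g(b_r)-\tilde f(a_r)+O(\eps^{-4/5}\omega_r).
\]
By \eqref{eq:trunc}, $Pg-\tilde f=-(f-\pi(f))+o(1)V$. Sum over the block. Step 1 bounds $H_t-H_s$ and the contribution of the roots. With \eqref{eq:rough} and \eqref{eq:osc} we obtain
\begin{equation}\label{eq:avg}
\Big|\sum_{s<r\le t}(f(a_r)-\pi(f))\Big|\le CA\eps^{-4/5}(\eps Y+\eps^{0.99}L)+o(1)Y=o(1)(Y+L).
\end{equation}
The choice $f=V$ gives $Y\le(\pi(V)+1)L$. The last claim of the lemma then follows from \eqref{eq:avg}.

\medskip\noindent\textbf{Step 3: C3 does not occur.} Summing over blocks, $\sum_{r\le\tau}V(a_r)\le(\pi(V)+1)(N+L)\le K_3\eps n$. By \eqref{eq:osc} and \eqref{eq:R}, $S_\tau\le CA\eps^{0.99}(N+L)=o(\eps^{1.9}n)$. At most $2N+C\sum_{r\le\tau}\omega_r=o(n)$ vertices have been discovered, so on $\cE_0$ some eligible vertices remain. Hence $\tau=N$ w.h.p.
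\end{proof}

\subsection{The parabolic drift}
\begin{lemma}\label{lem:depletion}
Uniformly in $t\le N$ and $a\in[h_n,A]$,
\[
\frac{\Gamma_t^{\mathsf 1}(a)P\chi_n(a)-\Gamma_t^{\chi_n}(a)}{1-\Gamma_t^{\mathsf 1}(a)}=-\frac{t}{dm_1n}\var(a)+o_\dP(\eps)V(a).
\]
\end{lemma}

\begin{proof}
We work on $\{\tau=N\}$, where the denominator is $1-o(1)$. By \eqref{eq:thetabound}, the functions $(1+a)\Gamma_t^{\mathsf 1}(a)$ and $\Gamma_t^{\chi_n}(a)$ and their derivatives are $O(\eps V(a)^{0.99})$ on $I$. Also $\var(a)\le C(1+a^2)$. Large values of $a$ therefore contribute an arbitrarily small multiple of $\eps V(a)$. On compact sets, $\Gamma_t^{\mathsf 1}/\eps$ and $\Gamma_t^{\chi_n}/\eps$ are uniformly Lipschitz. It is thus enough to treat one fixed $a\in I$.

Let $\varphi$ be either $1$ or $(d-1)w$. The function $g(a'',b):=\theta_a(b,a'')\varphi(a'')$ is a test function of size $C\eps^{-4/5}$. By the symmetry of $\mu$,
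\[
Pg(a'')=\frac{p(a,a'')\varphi(a'')}{\nu(a'')}\le CV(a''),\qquad\pi(Pg)=\frac{P(\chi\varphi)(a)}{m_1}.
\]
Summing \eqref{eq:rough} and Lemma~\ref{lem:avg} over blocks, $\sum_{r<t}g(a_r,b_r)=t\,\pi(Pg)+o_\dP(\eps n)$. That is,
\[
\Gamma_t^{\mathsf 1}(a)=\frac{t\,P\chi(a)}{dm_1n}+o_\dP(\eps),\qquad\Gamma_t^{\chi_n}(a)=\frac{t\,P(\chi^2)(a)}{dm_1n}+o_\dP(\eps).
\]
Since $P\chi_n(a)\to P\chi(a)$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:bm}}
All the error terms are additive in time. It is therefore enough to prove the three estimates uniformly over blocks, with errors $o_\dP(\eps L)$, $o_\dP(L)$ and $o_\dP(L)$ respectively. The third one follows from \eqref{eq:Omega} and Lemma~\ref{lem:avg}, which even give $A\Omega=o_\dP(\eps L)$.

Let $M_t:=\sum_{r\le t\wedge\tau}(\chi_n(b_r)-\dE_r\chi_n(b_r))$. This is a martingale with increments bounded by $CA$. By \eqref{eq:step}, \eqref{eq:chin} and Lemma~\ref{lem:depletion},
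\[
\dE_r\chi_n(b_r)-w(a_r)=\delta_n\chi(\hs)p(a_r,\hs)-\frac r{dm_1n}\var(a_r)+o_\dP(\eps)V(a_r)+O(A\kappa_r).
\]
We sum this over a block using Lemma~\ref{lem:avg}, \eqref{eq:means} and \eqref{eq:kappa}. For the second term we sum by parts, the factor $r/n$ being monotone and $O(\eps)$. With \eqref{eq:incr}, this gives
\[
X_t-X_s=M_t-M_s+(t-s)\Big(\beta\delta_n-\gamma\frac{s+t}{2n}\Big)+o_\dP(\eps L).
\]
Next, \eqref{eq:step} applied to $\chi_n$ and $\chi_n^2$, together with \eqref{eq:trunc} and \eqref{eq:chin}, gives
\[
\dE_r[(M_r-M_{r-1})^2]=\var(a_r)+o(1)V(a_r)+O(A^2\kappa_r).
\]
By Lemma~\ref{lem:avg}, the sum of these conditional variances over a block is $\sigma^2(t-s)+o_\dP(L)$. By the Azuma--Hoeffding inequality, used as for \eqref{eq:rough}, the same holds for the sum of the $(M_r-M_{r-1})^2$.

We now use the Skorokhod embedding for martingales \cite[Theorem A.1]{HH}. It represents $M_t=B(T_t)$, in such a way that, conditionally on the past of the embedding, $T_r-T_{r-1}$ and $(M_r-M_{r-1})^2$ have the same mean, and the $k$-th moment of the former is at most $C^kk!$ times that of the latter. We couple this representation with the exploration through $M$. The variables $T_r-T_{r-1}-(M_r-M_{r-1})^2$ are martingale differences whose conditional $k$-th absolute moments are at most $k!(CA^2)^k$. By Bernstein's maximal inequality, their partial sums over $L$ steps exceed $\eps^{1/2}L$ with probability at most $2\exp(-c\eps L/A^4)=o(e^{-\ell})$. Hence $T_t-T_s=\sigma^2(t-s)+o_\dP(L)$ uniformly over blocks. \qed

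\section{Sizes of the components}\label{sec:sizes}
\subsection{Components as excursions}
Suppose that a component $\cC$ is explored during the steps $(s,t]\subseteq(0,N]$. Then $X$ is at its running minimum at times $s$ and $t$. Counting pushes and pops, $t-s=(d-1)|\cC|+O(1+\sum_{s<r\le t}\omega_r)$. Thus
\begin{equation}\label{eq:size}
X_t-X_s=O(1),\qquad(d-1)|\cC|=t-s+o_\dP(1)(t-s+L).
\end{equation}
The number of roots chosen during any interval $(s,t]$ is at least $c(R_t-R_s)$. The next lemma shows that a large component cannot be missed for long.

\begin{lemma}\label{lem:late}
Let $s,k$ and $m\ge\log n$ be deterministic. Outside an event of probability at most $e^{-km/(2n)}+o(1)$, if some component with at least $m$ vertices is untouched after step $s$, then one of the next $k$ roots lies in such a component.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:high}, w.h.p.\ every such component has at least $m/2$ eligible vertices. Condition on the pairing, the field and the first $s$ steps. As long as the component is untouched, each new root falls in it with probability at least $m/(2n)$.
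\end{proof}

\subsection{Inside the window: proof of (ii)}
Here $\eps$ is of order $n^{-1/3}$ and $L$ of order $n^{2/3}$. As $z_0$ is arbitrary, Proposition~\ref{prop:bm} shows that $n^{-1/3}X_{\lfloor zn^{2/3}\rfloor}$ converges in law, locally uniformly, to
\[
X^\infty(z):=\sigma B(z)+\beta\lambda z-\gamma z^2/2.
\]
By Brownian scaling, the process $X^\infty((\sigma/\gamma)^{2/3}z)$ is distributed as a positive multiple of $B(z)+K_2\lambda z-z^2/2$. Its excursion lengths in the original time are thus $(d-1)K_1\zeta_i(K_2\lambda)$.

The completion times of the components are times of running minimum of $X$, and the values of $X$ at consecutive such times differ by $O(1)$. Under these conditions, \cite[Lemmas 7 and 8]{Al} show that the point process of the pairs (starting time, duration) of the components, divided by $n^{2/3}$, converges in law, vaguely on $[0,\infty)\times(0,\infty)$, to that of the excursions of $X^\infty$. By \eqref{eq:size}, the durations are asymptotically $d-1$ times the sizes.

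It remains to exclude large components that are found late or never. Fix $\xi,z_1,K>0$. Since $X^\infty\to-\infty$, \eqref{eq:R} provides $z_2$ such that, with limiting probability as close to $1$ as we wish, at least $Kn^{1/3}$ roots are chosen between times $z_1n^{2/3}$ and $z_2n^{2/3}$. Apply Lemma~\ref{lem:late} and let $K\to\infty$. The upper limit of the probability that a component with at least $\xi n^{2/3}$ vertices is untouched at time $z_1n^{2/3}$ is then at most the probability that $X^\infty$ has an excursion of length at least $\xi$ starting at or after $z_1$. This tends to $0$ as $z_1\to\infty$, because the lengths are square summable. \qed

\subsection{Outside the window: proof of (i) and (iii)}
Now $\eps=|\delta_n|$, $\ell\sim\log(\eps^3n)\to\infty$ and $L=o(\eps n)$. Let $z_\star:=2\beta/\gamma$ in case (i) and $z_\star:=0$ in case (iii), and take $z_0:=z_\star+3$. Let $L_\star:=2\sigma^2L/\beta^2$. By \eqref{eq:const},
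\[
\frac{z_\star}{d-1}=2K_1K_2\ \text{ in case (i)},\qquad\frac{L_\star}{d-1}\sim\frac{2K_1}{K_2^2}\,\eps^{-2}\log(\eps^3n).
\]
By \eqref{eq:size}, it is enough to estimate the durations of the components.

\medskip\noindent\textbf{The giant.} Since $\sqrt{\eps n}=o(\eps^2n)$, Proposition~\ref{prop:bm} gives, uniformly in $z\le z_0$,
\[
\frac{X_{\lfloor z\eps n\rfloor}}{\eps^2n}\longrightarrow\operatorname{sign}(\delta_n)\beta z-\frac{\gamma z^2}2\quad\text{in probability}.
\]
This parabola is positive on $(0,z_\star)$, and negative and decreasing after $z_\star$. By \eqref{eq:R}, for fixed $z_\star\le z<z'\le z_0$, w.h.p.\ at least $c(z,z')\eps^2n$ roots are chosen between times $z\eps n$ and $z'\eps n$. In case (i), it also follows that a single component is explored from time $o_\dP(\eps n)$ to time $(z_\star+o_\dP(1))\eps n$. Its size is $(1+o_\dP(1))2K_1K_2\eps n$, which is $(1+o_\dP(1))\eta(h_n)n$ by Lemma~\ref{lem:slope}. We call it the giant.

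\medskip\noindent\textbf{Upper bound for the other components.} Rescale time by $\eps n$ and apply L\'evy's modulus of continuity. As $\log(\eps n/L)\le\ell$, we get, uniformly in $0\le T\le T'\le C\eps n$ with $T'-T\ge cL$,
\[
|B(T')-B(T)|\le(1+o_\dP(1))\sqrt{2(T'-T)\ell}.
\]
If a component is explored during $(s,t]\subseteq(0,N]$ with $t-s\ge L_\star$, then Proposition~\ref{prop:bm} and \eqref{eq:size} imply
\[
\Big|\beta\delta_n-\gamma\frac{s+t}{2n}\Big|\le\beta\eps\Big(\sqrt{\frac{L_\star}{t-s}}+o_\dP(1)\Big).
\]
For a component other than the giant, the left-hand side is at least $(\beta-o_\dP(1))\eps$, whether it is explored before or after the giant. Hence $t-s\le(1+o_\dP(1))L_\star$.

This covers all non-giant components started before time $(z_\star+2)\eps n$, since w.h.p.\ they are completed by time $N$. Fix $\xi>0$, and apply Lemma~\ref{lem:late} with $s=\lfloor(z_\star+1)\eps n\rfloor$, $k=\lfloor c\eps^2n\rfloor$ and $m=(1+\xi)L_\star/(d-1)$. We have $km/n\ge c'\ell\to\infty$. So w.h.p.\ no component with at least $m$ vertices is untouched at time $s$. All non-giant components therefore have fewer than $m$ vertices.

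\medskip\noindent\textbf{Lower bound.} Fix a small $\xi>0$. On $J:=[(z_\star+\xi)\eps n,(z_\star+2\xi)\eps n]$, the drift $\beta\delta_n-\gamma r/n$ is at least $-(\beta+2\gamma\xi)\eps$. Let $\beta':=\beta+3\gamma\xi$ and $L':=(1-\xi)2\sigma^2L/\beta'^2$, and let $\xi'>0$ be a constant, small enough in terms of $\xi$. Call a time $T$ \emph{steep} if
\[
\big|B(T+x)-B(T)-\beta'\eps x/\sigma^2\big|\le\xi'\eps L\qquad\text{for all }x\in[0,\sigma^2L'].
\]
Since $\eps L/\sqrt L\to\infty$, the probability that $|B|\le\xi'\eps L$ on $[0,\sigma^2L']$ tends to $1$. This event is symmetric. By the Cameron--Martin formula and Jensen's inequality, a given $T$ is thus steep with probability at least
\[
(1-o(1))\exp\Big(-\frac{\beta'^2\eps^2L'}{2\sigma^2}\Big)\ge\tfrac12e^{-(1-\xi)\ell}.
\]
A deterministic interval of length $c\eps n$ contains $c'e^\ell/\ell$ disjoint intervals of length $\sigma^2L'$, so w.h.p.\ it contains a steep time. Given $i$, choose $i$ such intervals inside $\sigma^2J$, at distance of order $\eps n$ from each other and from the ends of $\sigma^2J$.

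Let $T$ be a steep time in one of them, and let $s$ be the first step with $T_s\ge T$. By Proposition~\ref{prop:bm}, $T_s-T=o_\dP(L)$, and w.h.p.\ $[s,s+L']\subseteq J$ and $T_r\le T+\sigma^2L'$ for $r\le s+(1-\xi)L'$. For $\xi L'\le r-s\le(1-\xi)L'$, the same proposition gives
\[
S_r\ge X_r-X_s\ge\gamma\xi\eps(r-s)-2\xi'\eps L-o_\dP(\eps L)>0.
\]
These steps all belong to one component, of duration at least $(1-3\xi)L'$. It is not the giant. By the upper bound, the $i$ components obtained in this way are distinct. Since $L'/L_\star\to1$ as $\xi\to0$, the proof is complete. \qed

\subsection{Proof of Corollary~\ref{cor}}
By passing to subsequences, we may assume that $h_n\to h\le\hs$ and that $\delta_nn^{1/3}$ has a limit in $[0,\infty]$. If $h<\hs$, the convergence follows from the fixed-level result \cite[Theorem 1.1]{CK}, the monotonicity of $|\cC_1^{(n)}|$ in the level, and the continuity of $\eta$ at $h$ \cite{AC1}. If $h=\hs$ and $\delta_nn^{1/3}\to\infty$, it is Theorem~\ref{thm:main}(i). If $\delta_nn^{1/3}\to\lambda<\infty$, then $\eta(h_n)n=O(n^{2/3})$ by Lemma~\ref{lem:slope}. The variable $\zeta_1(K_2\lambda)$ is unbounded, because Wiener measure has full support. By Theorem~\ref{thm:main}(ii), the convergence fails. \qed

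\appendix
\section{Appendix}
\subsection{Proof of Proposition~\ref{prop:graph}}
The first two computations are made for the unconditioned pairing. Conditioning on simplicity multiplies the bounds by a constant, and the first computation shows that a simple graph is connected w.h.p.

\medskip\noindent\textbf{Expansion.} We use the first moment method of \cite{Bo88}. A given set of $2m$ half-edges is paired within itself with probability $\binom{dn/2}m/\binom{dn}{2m}\le\binom{dn/2}m^{-1}$. Let $\mathrm H$ be the binary entropy in natural units, and recall that $e^{r\mathrm H(m/r)}/\sqrt{8m}\le\binom rm\le e^{r\mathrm H(m/r)}$. By the concavity of $\mathrm H$, the expected number of sets of $k\le n/2$ vertices with at most $\xi dk$ outgoing edges is at most
\[
C\sqrt k\,\exp\Big(n\mathrm H(k/n)+dk\,\mathrm H(\xi)-(1-\xi)\frac d2\,n\mathrm H(k/n)\Big).
\]
Since $n\mathrm H(k/n)\ge k\log(n/k)\ge k\log2$, this is at most $C\sqrt k\,(k/n)^{2k/5}$ for small $\xi$. The sum over $k\ge3$ is $O(n^{-6/5})$, and $k\le2$ is impossible in a simple graph. Cheeger's inequality gives the spectral gap.

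\medskip\noindent\textbf{Non-backtracking returns.} Let $r_k(x)$ be the probability that a non-backtracking random walk from $x$ is at $x$ at time $k$. We claim that $\dE r_k(x)\le C/n$ for $1\le k\le n^{1/5}$. As in \cite{BS}, reveal the pairing along the walk, and call \emph{coincidence} a step along a new edge that lands on a visited vertex. A return requires a coincidence, and two of them occur with probability $O(k^4/n^2)=O(1/n)$.

Suppose that there is exactly one, at step $m$, landing on the vertex visited at time $j<m$. For given $(m,j)$, this has probability $O(1/n)$. To be at $x$ at time $k$, the walk must then turn around the cycle some number of times and retrace its first $j$ steps. This forces $j\le k-m$ and determines its last $k-m$ steps. The total is at most $\frac Cn\sum_{m\le k}(k-m+1)(d-1)^{-(k-m)}\le C/n$.

\medskip\noindent\textbf{The Green function.} Let $Q_t$ be the heat kernel of the rate one walk, so that $G=\int_0^\infty(Q_t-1/n)\,dt$. On an expander $|Q_t(x,y)-1/n|\le e^{-c_0t}$, hence
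\[
\sum_y|G(x,y)|\le\int_0^\infty\min(2,ne^{-c_0t})\,dt\le C\log n.
\]
Moreover, the times $t\ge t_0:=C\log n$ contribute at most $1/n$ to $G(x,y)$, and likewise to $G_{\Td}$.

Lift the walk to the universal cover $\Td$. Given that the lift is at distance $k$ from its start, the walk is distributed as the endpoint of a non-backtracking walk of length $k$. For $\mathrm{dist}(x,y)\le1$, the terms $k\le1$ make up exactly the corresponding heat kernel of $\Td$. For $k\ge2$, the endpoint lies within distance $1$ of $x$ with probability at most $r_{k-1}(x)+r_k(x)+(d-1)r_{k+1}(x)$. For $t\le t_0$, the lift is at distance $k\ge n^{1/5}-1$ with probability at most $1/n$. Integrating over $t\le t_0$, we get $\dE[\kappa(x)\one_{\text{expander}}]\le Ct_0/n$. Non-expanders contribute $O(n^{-1/5})$ to $\dE\cK$. \qed

\subsection{Proof of Lemmas~\ref{lem:edges} and~\ref{lem:high}}
\begin{proof}[Proof of Lemma~\ref{lem:edges}]
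Non-expanders contribute $O(\|F\|_\infty n^{-6/5})$, so fix an expander. For an edge $(u,v)$, the law of $(\psi_u,\psi_v)$ is within total variation distance $C(\kappa(u)+\kappa(v))$ of $\mu$. The quenched mean of $\langle F\rangle$ is thus $\mu(F)+O(\|F\|_\infty\cK/n)$, which gives the first bound. Similarly, the quenched mean of $\langle F^2\rangle$ is at most $\mu(F^2)+C\|F\|_\infty^2\cK/n$.

For jointly Gaussian vectors, the maximal correlation between functions is the maximal correlation between linear functions \cite[Chapter 10]{Ja}. On functions of zero sum we have $G\ge\frac12\mathrm{Id}$, so the covariance matrix of $(\psi_u,\psi_v)$ is bounded below. The correlation between the values of $F$ on two edges is therefore at most $C\sum|G(x,y)|$, where $x$ runs over the ends of the first edge and $y$ over those of the second. By Proposition~\ref{prop:graph}, the quenched variance of $\langle F\rangle$ is at most
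\[
C\frac{\log n}n\Big(\mu(F^2)+\|F\|_\infty^2\frac{\cK}n\Big).
\]
Take square roots and use $\dE\cK\le C\log n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:high}]
On an expander $G\le c_0^{-1}\mathrm{Id}$. For a set $S$ of $k$ vertices, we thus have $\sum_{x\in S}\psi_x^2\ge r$ with quenched probability at most $2^{k/2}e^{-c_0r/4}$. A given vertex lies in at most $(ed)^k$ connected sets of size $k$. By a union bound, w.h.p.\ every connected set $S$ satisfies
\[
\sum_{x\in S}\psi_x^2\le C(|S|+\log n).
\]
This yields $K_0$, and also $\max W\le C(\log n)/A^2\le(\log n)/A$. Similarly, on an expander, $W(x)\ge k$ has probability at most $(Ce^{-cA^2})^k$. Non-expanders contribute $O(n^{101/A-6/5})$ to $\dE[e^{101W(x)}\one_{\cE_0}]$, so this expectation is bounded.

A vertex with $\kappa(x)\le1/20$ has variance at most $1.05\,g_0$, so it exceeds $A'$ with probability $o(1/n)$. There are at most $20\cK$ other vertices, and on an expander each exceeds $A'$ with probability at most $n^{-c}$. Hence $\max\psi\le A'$ w.h.p. The last condition in $\cE_0$ follows from Lemma~\ref{lem:edges}.
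\end{proof}

\subsection{Proof of Lemmas~\ref{lem:poisson} and~\ref{lem:slope}}
\begin{proof}[Proof of Lemma~\ref{lem:poisson}]
Let $f_0:=f-\pi(f)$ and $f_1:=(d-1)P(f_0\one_{[\hs,\infty)})$. Since $|f_1|\le CV^{1/2}$ on $I$, the function $f_1\one_{[\hs,\infty)}$ is in $L^2(\nu)$. By the symmetry of $\mu$, $\int f_1\chi\,d\nu=\int f_0\chi\,d\nu=0$. The Fredholm alternative provides $f_2\in L^2(\nu)$ with $f_2-\cL f_2=f_1\one_{[\hs,\infty)}$. Put $\tilde f:=f_0+f_1+(d-1)P(f_2\one_{[\hs,\infty)})$. It equals $f_0+f_2$ on $[\hs,\infty)$, so it solves the equation. By the Cauchy--Schwarz inequality,
\[
P|f_2|(a)\le\|f_2\|_{L^2(\nu)}\Big(\int\frac{p(a,b)^2}{\nu(b)}\,db\Big)^{1/2}\le C\exp\Big(\frac{\rho^2a^2}{2g_0(1+\rho^2)}\Big)\le CV(a).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:slope}]
\v{C}ern\'y and Locher \cite[Section 2]{CL} give, in $L^1(\nu)$, the first-order asymptotics of the percolation probability conditioned on the value at the root. (Their tree has degree $d+1$.) Integrated against $\nu$, their result reads
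\begin{equation}\label{eq:CL}
\eta(h)\sim2\,\frac{d-2}{d-1}\,\frac{m_1}{m_3}\Big(\int a\chi(a)^2\nu(a)\,da\Big)(\hs-h).
\end{equation}
Let $\phi:=\chi\sqrt\nu$ and $k(a,b):=(d-1)\mu(a,b)/\sqrt{\nu(a)\nu(b)}$. Then $\phi(a)=\int_{\hs}^\infty k(a,b)\phi(b)\,db$ for $a\ge\hs$, and
\[
(\partial_a+\partial_b)k=-\frac{(1-\rho)^2}{2\varsigma^2}(a+b)k.
\]
Integrate this identity against $\phi(a)\phi(b)$ over $[\hs,\infty)^2$. The left-hand side gives $2\int_{\hs}^\infty\phi\phi'=-\phi(\hs)^2$. Hence
\[
\nu(\hs)\chi(\hs)^2=\frac{(d-2)^2}{d(d-1)}\int a\chi(a)^2\nu(a)\,da.
\]
The slope in \eqref{eq:CL} is therefore
\[
\frac{2dm_1\nu(\hs)\chi(\hs)^2}{(d-2)m_3}=\frac{2\beta}{(d-1)\gamma}=2K_1K_2.\qedhere
\]
\end{proof}

\end{document}
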